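\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ack}{Ack}
\DeclareMathOperator{\inv}{inv}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp bounds for the hypergraph removal lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao proved a form of the hypergraph removal lemma in which the approximating hypergraph has bounded complexity. We show that for $d$-uniform hypergraphs this holds with bounds $\Ack_d(O(\log(1/\eps)))$, where $\Ack_d$ is the $d$th Ackermann function and $\eps$ is the proportion of edges removed. We then show that, for every $d\ge 2$, this is best possible up to the implied constant, even if no bound on the complexity is required. In particular, Fox's tower of logarithmic height is the true order of growth in the removal lemma for $K_k$, for every $k\ge5$. The earlier lower bounds were quasi-polynomial.
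\end{abstract}

\maketitle

\section{Introduction}

This paper determines how large the constants in the hypergraph removal lemma have to be. We begin with graphs, where the question is most familiar. Logarithms are to base $2$. Put $\Ack_1(n):=2^n$, and let $\Ack_{d+1}(n)$ be the result of applying $\Ack_d$ to the number $1$ a total of $n$ times; real arguments are rounded down. Thus $\Ack_2$ is the tower function.

The graph removal lemma goes back to Ruzsa and Szemer\'edi \cite{rsz}. For a fixed graph $H$ on $k$ vertices, it says that an $n$-vertex graph with at most $\delta n^k$ copies of $H$ can be made $H$-free by deleting $\eps n^2$ edges, provided $\delta$ is small enough in terms of $\eps$. Fox \cite{fox} proved that $1/\delta=\Ack_2(O(\log(1/\eps)))$ suffices. In the other direction, Behrend's construction \cite{behrend} shows that $1/\delta\ge(1/\eps)^{c\log(1/\eps)}$ is necessary for the triangle \cite{rsz}. The survey \cite{cf} describes this gap in detail.

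The extension to hypergraphs is due to Gowers \cite{gowers} and to Nagle, R\"odl, Schacht and Skokan \cite{nrs}, \cite{rs}. Tao \cite{tao} gave a stronger form, whose language we adopt.

\begin{definition}[Hypergraph systems]
A \emph{hypergraph system} consists of a finite set $J$, finite non-empty sets $(V_j)_{j\in J}$, an integer $d$, and a family $H_d$ of $d$-element subsets of $J$. We write $\mu$ for the uniform probability measure on $V_J:=\prod_{j\in J}V_j$, and $\E$ for expectation with respect to $\mu$. For $e\subseteq J$, let $\A_e$ be the algebra of subsets of $V_J$ that depend only on the coordinates in $e$. For an algebra $\B$ of subsets of $V_J$, we write $\B(x)$ for the atom containing $x$, and $\#\B$ for the number of atoms. The symbol $\vee$ denotes common refinement.
\end{definition}

Theorem 1.13 of \cite{tao} is the following statement with unspecified constants in place of $N$.

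\begin{theorem}[Removal lemma, upper bound]\label{upper}
Let $(J,(V_j)_{j\in J},d,H_d)$ be a hypergraph system with $d\ge2$, let $0<\eps<1/2$, and put
$$N:=\Ack_d(C\log(1/\eps)),$$
where $C$ is sufficiently large in terms of $|J|$. Suppose that the sets $E_e\in\A_e$, $e\in H_d$, satisfy $\mu(\bigcap_e E_e)\le 1/N$. Then there are sets $E'_e\in\A_e$ with
$$\bigcap_{e\in H_d}E'_e=\emptyset\qquad\text{and}\qquad\mu(E_e\setminus E'_e)\le\eps\ \text{ for all }e\in H_d.$$
Moreover, there are algebras $\B_f\subseteq\A_f$, for $|f|<d$, with $\#\B_f\le N$ and $E'_e\in\bigvee_{f\subsetneq e}\B_f$ for all $e\in H_d$.
\end{theorem}

For $d=2$ this is Fox's theorem, together with a known deduction of the complexity bound (see \cite{fz}). For $d\ge3$ the earlier bounds were at least $\Ack_d(\eps^{-c})$. Moshkovitz and Shapira \cite{ms} suggested that $\Ack_d(O(\log(1/\eps)))$ should be attainable. Our main result is that one can go no further.

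\begin{theorem}[Removal lemma, lower bound]\label{lower}
For every $d\ge2$ there are a $d$-uniform hypergraph $G_d$ on $5\cdot2^{d-2}$ vertices, with $G_2=K_5$, and a constant $c>0$, with the following property. For every sufficiently small $\eps>0$ there are a hypergraph system with $H_d=G_d$ and sets $E_e\in\A_e$ such that
$$\mu\Big(\bigcap_{e\in G_d}E_e\Big)\le\frac1{\Ack_d(c\log(1/\eps))},$$
while any sets $E'_e\in\A_e$ with empty intersection satisfy $\mu(E_e\setminus E'_e)>\eps$ for some $e\in G_d$.
\end{theorem}

\begin{corollary}[Fox's bound is sharp for cliques]\label{cliques}
Let $k\ge5$. There is $c>0$ such that, for every sufficiently small $\eps>0$, there are arbitrarily large $n$ and $n$-vertex graphs which have at most $n^k/\Ack_2(c\log(1/\eps))$ copies of $K_k$, and which cannot be made $K_k$-free by deleting $\eps n^2$ edges.
\end{corollary}

To our knowledge, all previous lower bounds for these removal lemmas, in any uniformity, were quasi-polynomial in $1/\eps$, and came from the constructions of Behrend \cite{behrend} and Rankin \cite{rankin}. Tower and Ackermann lower bounds were known for \emph{regularity} lemmas \cite{gowers-lb}, \cite{ms}, but those do not apply to removal.

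\begin{remark}
Theorem \ref{lower} concerns particular hypergraphs. We do not determine the bounds for $K_3$, for $K_4$, or for the $d$-uniform simplex, and we obtain nothing new about Szemer\'edi's theorem. The construction needs five vertices in order to multiply secrets that are hidden from every pair of vertices.
\end{remark}

The upper bound combines the coarse and fine approximations of \cite{tao} with the entropy increment of \cite{fox}. The lower bound is organised as a communication protocol; links of this kind go back to Chandra, Furst and Lipton \cite{cfl}. It borrows Behrend's sum of squares, and the use of concentration of measure in place of an exact value of that sum, as in Alon, Moitra and Sudakov \cite{ams}. It also uses Shamir's secret sharing \cite{shamir}, with the multiplication of Ben-Or, Goldwasser and Wigderson \cite{bgw}, and the restriction of low degree extensions to random curves \cite{bf}, \cite{bfls}. Lemma \ref{compare} is close in spirit to the induced matchings of Fischer et al.\ \cite{flnrrs}. The main new step is the halving lemma (Lemma \ref{halving}). It rests on the observation that when a short vector is split into two shares modulo a large number, the carries are sparse.

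Theorem \ref{upper} is proved in Sections \ref{sec-bal} and \ref{sec-upper}. Sections \ref{sec-state}--\ref{sec-halving} prove the lower bounds, and can be read independently.

\section{Pseudorandomness and the balancing lemma}\label{sec-bal}

Fix a hypergraph system with $H_d\neq\emptyset$, and put $\kappa:=2^{|J|}$. In this section and the next, implied constants depend only on $|J|$. Let $\partial e$ be the set of subsets of $e$ of size $|e|-1$, and define $H_j:=\bigcup_{e\in H_{j+1}}\partial e$ for $1\le j<d$.

As in \cite{tao}, the \emph{discrepancy} of $E\in\A_e$ relative to $\B\subseteq\A_e$ is
$$\Delta_e(E|\B):=\max_{S_f\in\A_f}\Big|\E\Big(\big(1_E-\E(1_E|\B)\big)\prod_{f\in\partial e}1_{S_f}\Big)\Big|.$$
Suppose that $u$ is a product of $[0,1]$-valued functions, each measurable with respect to some $\A_{e'}$ with $e\not\subseteq e'$. Freezing the coordinates outside $e$ and using convexity, we get
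\begin{equation}\label{disc}
\big|\E\big((1_E-\E(1_E|\B))u\big)\big|\le\Delta_e(E|\B).
\end{equation}
We need the following standard lemma (compare \cite{fk} and \cite[Section 2]{tao}).

\begin{lemma}[Weak regularity]\label{weak}
Let $2\le j\le d$ and $\eta>0$. Let $\Pa_e\subseteq\A_e$, $e\in H_j$, and $\B_f\subseteq\A_f$, $f\in H_{j-1}$, be algebras. Then there are algebras $\B_f\subseteq\B'_f\subseteq\A_f$ with $\#\B'_f\le2^{\kappa/\eta^2}\#\B_f$ such that $\Delta_e(A|\bigvee_{f\in\partial e}\B'_f)\le\eta$ for every $e\in H_j$ and every atom $A$ of $\Pa_e$.
\end{lemma}

\begin{proof}
Start with $\B'_f=\B_f$. While the conclusion fails for some $e$ and $A$, adjoin the sets $S_f$ that witness this to the algebras $\B'_f$. By Cauchy--Schwarz and Pythagoras, this raises the \emph{energy}
$$\sum_{e\in H_j}\sum_A\Big\|\E\Big(1_A\Big|\bigvee_{f\in\partial e}\B'_f\Big)\Big\|_2^2$$
by more than $\eta^2$. The energy lies in $[0,\kappa]$.
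\end{proof}

\begin{definition}[Balanced points]
A \emph{$j$-complex} $\B$ is a family of algebras $\B_f\subseteq\A_f$ indexed by $f\in H_1\cup\dots\cup H_j$. For $e\subseteq J$ put $\B[e]:=\bigvee_{f\subseteq e}\B_f$. A point $x$ is \emph{$M$-balanced} if
$$\big|\mu(S\,|\,\B[J](x))-\mu(S\,|\,\B[e](x))\big|\le1/M\quad\text{for all }e\subseteq J\text{ and }S\in\A_e.$$
The same inequality then holds for $\A_e$-measurable functions with values in $[0,1]$.
\end{definition}

The next lemma replaces both the regularity lemma and the counting lemma at orders below $d$.

\begin{lemma}[Balancing lemma]\label{balance}
Let $1\le j<d$ and $M\ge2$, and let $\B_f\subseteq\A_f$, $f\in H_j$, have at most $M$ atoms each. Then there are a number $M\le L\le\Ack_j(M^{O(1)})$, an extension of this family to a $j$-complex $\B$ whose algebras have at most $L$ atoms, and sets $Z_f\in\B[f]$ with $\mu(Z_f)\le1/M$ for $f\in H_j$, with the following property. Every $x\notin\bigcup_fZ_f$ is $M$-balanced and satisfies $\mu(\B[J](x))\ge1/L$.
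\end{lemma}

\begin{proof}
If $j=1$, let $Z_f$ be the union of the atoms of $\B_f$ of measure less than $M^{-2}$, and take $L=M^{2|J|}$. The atoms of $\B[J]$ are product sets, so every point is balanced.

Now let $j\ge2$, assume the lemma for $j-1$, and put $\gamma:=(3M^2)^{-\kappa}/(16\kappa M)$. We run the following iteration.

\begin{itemize}
\item Step 0. Let $\B_g$ be trivial for $g\in H_{j-1}$, and put $M':=\lceil1/\gamma\rceil$.
\item Step 1. Apply the induction hypothesis to the $\B_g$, with parameter $M'$. This gives a $(j-1)$-complex $\B^-$, a number $L'$, and sets $Z_g$. For $f\in H_j$ put $\C_f:=\B^-[f]=\bigvee_{g\in\partial f}\B^-[g]$.
\item Step 2. By Lemma \ref{weak}, refine each $\B^-[g]$ to an algebra $\B'_g\subseteq\A_g$ so that $\D_f:=\bigvee_{g\in\partial f}\B'_g$ satisfies $\Delta_f(A|\D_f)\le\gamma/L'$ for all atoms $A$ of $\B_f$. Put $b_{f,A}:=\E(1_A|\D_f)-\E(1_A|\C_f)$.
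\item Step 3. If $\sum_f\sum_A\|b_{f,A}\|_2^2\le\gamma^4$, stop. Otherwise replace $\B_g$ by $\B'_g$, replace $M'$ by $\lceil(L')^\kappa2^{\kappa(L'/\gamma)^2}\rceil$, and return to Step 1.
\end{itemize}

Each return raises the energy by at least $\gamma^4$, so there are $M^{O(1)}$ rounds. In one round $M'$ grows by at most $O(1)$ applications of $\Ack_{j-1}$. Hence the final $L'$ satisfies $L:=L'/\gamma\le\Ack_j(M^{O(1)})$. Let $\B$ consist of the final $\B^-$ and the given algebras $\B_f$.

For a point $x$, write $A_f:=\B_f(x)$ and $p_f:=\mu(A_f|\C_f(x))$. Let $Z_f$ be the set of $x$ for which
$$p_f<\frac1{3M^2},\qquad\text{or}\qquad\E\big(|b_{f,A_f}|\,\big|\,\C_f(x)\big)>\gamma,\qquad\text{or}\qquad x\in\bigcup_{g\in\partial f}Z_g.$$
These three events lie in $\B[f]$. Their measures are at most $1/(3M)$, $M\gamma$ and $\kappa\gamma$ respectively, so $\mu(Z_f)\le1/M$.

Fix $x\notin\bigcup_f Z_f$. Write $Q_e:=\B[e](x)$ and $Q^-_e:=\B^-[e](x)$, and omit the subscript when $e=J$. Then $Q=Q^-\cap\bigcap_fA_f$, $\mu(Q^-)\ge1/L'$, and $x$ is $(1/\gamma)$-balanced for $\B^-$. On $Q^-$ we have
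$$1_{A_f}=p_f+b_{f,A_f}+\big(1_{A_f}-\E(1_{A_f}|\D_f)\big).$$
Let $e\subseteq J$ and $S\in\A_e$. In $\E(1_S\prod_f1_{A_f}|Q^-)$, replace $1_{A_f}$ by $p_f$ for each $f\not\subseteq e$ in turn. The third term of the decomposition contributes at most $(\gamma/L')/\mu(Q^-)\le\gamma$, by \eqref{disc}. The second contributes at most $\E(|b_{f,A_f}|\,|\,Q^-)\le2\gamma$, by balance. What remains is $\A_e$-measurable, so we may replace $Q^-$ by $Q^-_e$ at a further cost of $\gamma$. Therefore
\begin{equation}\label{count}
\big|\mu(S\cap Q|Q^-)-\pi_e\,\mu(S|Q_e)\big|\le4\kappa\gamma,\qquad\text{where }\pi_e:=\mu(Q_e|Q_e^-)\prod_{f\not\subseteq e}p_f.
\end{equation}
Taking $e=\emptyset$ and $S=V_J$ gives $\mu(Q|Q^-)\ge(3M^2)^{-\kappa}-4\kappa\gamma\ge8\kappa M\gamma$. In particular $\mu(Q)\ge1/L$. For general $e$, applying \eqref{count} to both $S$ and $V_J$ gives
$$\big|\mu(S\cap Q|Q^-)-\mu(S|Q_e)\,\mu(Q|Q^-)\big|\le8\kappa\gamma.$$
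Dividing by $\mu(Q|Q^-)$ shows that $x$ is $M$-balanced.
\end{proof}

\section{Proof of the upper bound}\label{sec-upper}

We now prove Theorem \ref{upper}. We first build a sequence of algebras from the sets $E_e$ alone, and only afterwards choose the measure whose entropy is to increase.

Put $T:=\lceil60\kappa\ln(1/\eps)\rceil$ and $M_0:=\lceil4\kappa/\eps\rceil$, and let $\Pa^0_f$ be trivial for $f\in H_{d-1}$. Suppose that $\Pa^t_f\subseteq\A_f$ have been defined, with at most $M_t$ atoms. Lemma \ref{balance} extends them to a $(d-1)$-complex $\B^t$, with a number $L_t$ and sets $Z_f^t$. Put
$$\eta_t:=\frac{(\eps/8\kappa)^\kappa}{4\kappa L_t},\qquad M_{t+1}:=\big\lceil L_t^\kappa2^{\kappa/\eta_t^2}\big\rceil.$$
By Lemma \ref{weak} we may refine each $\B^t[f]$ to an algebra $\Pa^{t+1}_f\subseteq\A_f$ with at most $M_{t+1}$ atoms, in such a way that
$$\Delta_e(E_e|\D_e^{t+1})\le\eta_t\quad\text{for }e\in H_d,\qquad\text{where }\D^t_e:=\bigvee_{f\in\partial e}\Pa_f^t.$$
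With $\C^t_e:=\B^t[e]$ we have $\D_e^t\subseteq\C_e^t\subseteq\D_e^{t+1}$. The number $M_{t+1}$ is bounded by $O(1)$ applications of $\Ack_{d-1}$ to $M_t$. Hence $M_T\le N$ if $C$ is large.

Let $\nu$ be a non-negative measure on $V_J$, of largest possible mass, subject to
$$\nu(A)\le\mu(A\cap E_e)\quad\text{for all }e\in H_d\text{ and all atoms }A\text{ of }\D^T_e.$$
Let $V_J\setminus E'_e$ be the union of the atoms of $\D_e^T$ for which equality holds. By maximality every point lies in one of these sets, so $\bigcap_eE'_e=\emptyset$. Also $E'_e\in\D^T_e$, and $\mu(E_e\setminus E'_e)\le\nu(V_J)$. It therefore suffices to show that $\nu(V_J)\le\eps$.

Suppose not, and rescale $\nu$ to be a probability measure. For an algebra $\C\subseteq\D^T_e$ put $g_\C(x):=\nu(\C(x))/\mu(\C(x))$. Then
\begin{equation}\label{dom}
g_\C\le\eps^{-1}\E(1_{E_e}|\C).
\end{equation}
So the entropy $h(\C):=\E(g_\C\ln g_\C)$ lies in $[0,\ln(1/\eps)]$, and it increases under refinement. By the pigeonhole principle there is $t<T$ with
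$$\sum_{e\in H_d}\big(h(\D_e^{t+1})-h(\C_e^t)\big)\le\frac1{60}.$$
Write $g_e$ and $g'_e$ for the densities belonging to $\C_e^t$ and $\D_e^{t+1}$, and put $S_e:=\{g'_e<g_e/2\}$. The $e$th summand above equals $\E(g_e\psi(g'_e/g_e))$, where $\psi(u):=u\ln u-u+1$. This function is non-negative, and exceeds $1/7$ on $[0,1/2]$. Consequently
$$\int\sum_e\mu(S_e|\C^t_e(x))\,d\nu(x)=\sum_e\E(g_e1_{S_e})<\frac18,$$
and the integrand exceeds $1/4$ on a set of $\nu$-measure less than $1/2$. Next, $\nu(g_e<1/4\kappa)\le1/4\kappa$ for each $e$. Finally, \eqref{dom} gives $\nu(Z^t_f)\le1/(\eps M_t)\le1/4\kappa$ for each $f$. So there is a point $x\notin\bigcup_fZ_f^t$ with
$$\sum_e\mu(S_e|\C_e^t(x))\le\frac14\qquad\text{and}\qquad g_e(x)\ge\frac1{4\kappa}\ \text{ for all }e.$$

Let $Q:=\B^t[J](x)$. Since $x$ is balanced, $\mu(\bigcup_eS_e|Q)\le1/4+\kappa/M_t\le1/2$. On $Q\setminus\bigcup_eS_e$ we have $\E(1_{E_e}|\D_e^{t+1})\ge\eps g'_e\ge\eps/8\kappa$ for all $e$. Replacing the factors one at a time with the help of \eqref{disc}, we conclude that
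$$\mu\Big(\bigcap_eE_e\Big)\ge\E\Big(\prod_e\E(1_{E_e}|\D^{t+1}_e)\Big)-\kappa\eta_t\ge\frac{(\eps/8\kappa)^\kappa}{2L_t}-\kappa\eta_t=\kappa\eta_t>\frac1{M_T}.$$
This contradicts the hypothesis and proves Theorem \ref{upper}. \qed

\section{Statement of the verification lemma}\label{sec-state}

We turn to the lower bound. Let $G$ be a hypergraph on $J$ without isolated vertices. Let $I\subseteq J$ be a set of five \emph{input vertices}, at most two of which lie in any one edge. Each vertex $j$ holds some data $x_j$ from a finite set $X_j$, and an edge $e$ sees $x_e:=(x_j)_{j\in e}$. A quantity is \emph{known to} a vertex or an edge if it is a function of the data which that vertex or edge sees. A \emph{relation} is a subset of $\prod_jX_j$.

The aim is to certify a relation by conditions on single edges. We may give the vertices extra data, as long as this looks uniformly random to every edge.

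\begin{definition}[Reductions]
A \emph{reduction} of a relation $R$ consists of the following.
\begin{itemize}
\item Finite non-empty sets $Y_j$, and a \emph{target relation} $R'\subseteq\prod_j(X_j\times Y_j)$.
\item For each edge $e$, a \emph{test}, which is a condition on $(x_e,y_e)$, and a \emph{message} $g_e(x_e,y_e)$, which is a bit string of fixed (possibly zero) length.
\item A set of \emph{accepted} values of the \emph{transcript} $(g_e)_{e\in G}$.
\item For each $x\in R$, a probability distribution for $y\in\prod_jY_j$, called \emph{honest}.
\end{itemize}
We say that $(x,y)$ \emph{passes} if it satisfies every test, has an accepted transcript, and lies in $R'$. We require two properties.
\begin{itemize}
\item (Soundness) For all $x$ and $y$, if $(x,y)$ passes then $x\in R$.
\item (Privacy) For every $x\in R$ and $e\in G$, the honest $y_e$ is uniformly distributed on $\prod_{j\in e}Y_j$.
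\end{itemize}
We allow the reduction itself to be drawn at random, independently of $x$, from a finite family all of whose members are sound and private. It has \emph{error} at most $\eta$ if, for every $x\in R$, the honest pair $(x,y)$ passes with probability at least $1-\eta$; the probability includes this draw. Its \emph{cost} is the maximum length of the transcript. A \emph{verifier} is a reduction whose target relation is the whole space.
\end{definition}

A reduction of $R$ to $R'$ can be followed by a reduction of $R'$, and then costs and errors add. (If the first honest pair falls outside $R'$, we choose the second batch of extra data uniformly.) A reduction of $R_1$ to $R_1'$ also reduces the conjunction of $R_1$ and $R_2$ to that of $R'_1$ and $R_2$.

\begin{definition}[Circuit relations]
A \emph{circuit relation of size $s$} asserts that a certain Boolean circuit, of fan-in two and with at most $s$ inputs and gates in total, outputs $1$. Each input bit must be known to some vertex of $I$, but may be an arbitrary function of that vertex's data.
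\end{definition}

Such a relation has a trivial verifier of cost at most $s$ and error $0$, which sends all the input bits. One can do far better. Let $\inv_d(s)$ be the least integer $n\ge0$ with $\Ack_d(n)\ge s$.

\begin{lemma}[Verification lemma]\label{verify}
For every $d\ge2$ there are a $d$-uniform hypergraph $G_d$ on $5\cdot2^{d-2}$ vertices, with $G_2=K_5$, a set $I$ of input vertices, and a constant $C_d$, such that the following holds. For all $s,L\ge1$, every circuit relation of size $s$ has a verifier of error at most $1/L$ and cost at most $C_d\inv_d(s)+2^{C_dL}$.
\end{lemma}

The proof occupies the next two sections. We first deduce the lower bounds.

\begin{proof}[Proof of Theorem \ref{lower} and Corollary \ref{cliques}, assuming Lemma \ref{verify}]
Let $X_j=\F_2^n$ for $j\in I$, and let the other $X_j$ be singletons. Let $R$ be the relation $\sum_{j\in I}x_j=0$. It has density $2^{-n}$ and is a circuit relation of size $O(n)$. So it has a verifier of error at most $1/2$ and cost $m=O_d(\inv_d(n)+1)$.

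Choose $x$ uniformly from $R$, and choose $y$ honestly. Fix a draw of the verifier for which $(x,y)$ passes with probability at least $1/2$. There is an accepted transcript $(\tau_e)$ such that $(x,y)$ passes with this transcript with probability at least $2^{-m-1}$. Put $V_j:=X_j\times Y_j$, and let $E_e\in\A_e$ be the set on which the test of $e$ holds and $g_e=\tau_e$. By soundness, $\mu(\bigcap_eE_e)\le2^{-n}$.

Suppose that $E'_e\in\A_e$ have empty intersection. Whenever $(x,y)$ lies in $\bigcap_eE_e$, it lies in some $E_e\setminus E'_e$. By privacy, and because no edge contains $I$, the pair $(x_e,y_e)$ is uniform for each edge $e$. Hence
$$\sum_e\mu(E_e\setminus E'_e)\ge2^{-m-1}.$$
Take $n:=\Ack_d(c\log(1/\eps))$ with $c$ small. Then $2^{-m-1}>\sqrt\eps$ for small $\eps$, and Theorem \ref{lower} follows.

For the corollary take $d=2$. Blow up the five classes to a common size $v$, which may be arbitrarily large, and add $k-5$ further classes of size $v$, each joined completely to all the other classes. The resulting $k$-partite graph has at most $2^{-n}v^k$ copies of $K_k$. Extend $(x,y)$ by independent uniform choices to a random $k$-tuple of vertices. This tuple spans a clique with probability greater than $\sqrt\eps$, and contains any given edge with probability $v^{-2}$. So destroying all cliques takes more than $\sqrt\eps\,v^2$ deletions, which exceeds $\eps(kv)^2$ for small $\eps$.
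\end{proof}

\section{Proof of the verification lemma}\label{sec-verify}

We start with a way of comparing a long string with a shared secret by means of messages of bounded length.

\begin{lemma}[Comparison lemma]\label{compare}
Let $\ell,t\ge1$. There are an $\F_2$-linear map $\phi:\{0,1\}^\ell\to\{0,1\}^{10\ell}$, a power of two $W=O(\ell)$, and functions $\rho_1,\dots,\rho_t:\{0,1\}^\ell\times\Z_W^{10\ell}\to\Z_{16t}$ with the following property. If $\sigma_1+\dots+\sigma_t=\phi(b)$ in $\Z_W^{10\ell}$, then for every $u\in\{0,1\}^\ell$,
\begin{equation}\label{criterion}
u=b\quad\Longleftrightarrow\quad\sum_i\rho_i(u,\sigma_i)\in\{0,-1,\dots,-(t-1)\}.
\end{equation}
\end{lemma}

\begin{proof}
By the Gilbert--Varshamov bound, we can choose $\phi$ so that distinct inputs have images at Hamming distance at least $10\ell/4$. Choose $20\ell\le W<40\ell$. With $c:=\phi(u)$, the distance between $\phi(u)$ and $\phi(b)$ is
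$$D=\|c\|^2+\langle\mathbf 1-2c,\phi(b)\rangle.$$
Let $D_i\in\{0,\dots,W-1\}$ be the residue of $\langle\mathbf 1-2c,\sigma_i\rangle$, with $\|c\|^2$ added when $i=1$. Put $\rho_i:=\lfloor16tD_i/W\rfloor$. Since $\sum_iD_i\equiv D\pmod W$, the sum $\sum_i\rho_i$ is congruent modulo $16t$ to an integer in $(16tD/W-t,\,16tD/W]$. If $u=b$, this interval is $(-t,0]$. Otherwise $1/16<D/W\le1/2$, and the interval lies in $(0,8t]$.
\end{proof}

Consider first the graph $K_5$, with $I=J=\{1,\dots,5\}$. Reading indices modulo $5$, call $\{j,j+1\},\{j,j+2\}$ the \emph{first pair} of edges at $j$, and $\{j,j+3\},\{j,j+4\}$ the \emph{second pair}. A bit string is \emph{shared among} a set of vertices if it is the bitwise sum of strings known to these vertices, one for each. To \emph{share} a given string is to choose such summands uniformly at random and add them to the vertices' data.

\begin{definition}[Query relations]
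A \emph{query relation of length $\ell$} asserts, for each vertex $j$, that
$$a_j=a'_j\qquad\text{and}\qquad F_j(x_j,a_j)=b_j.$$
Here $F_j$ is an arbitrary function, $a_j$ is shared among the two ends of one edge of the first pair at $j$, $a'_j$ is shared among the two ends of the other, and $b_j$ is shared among all five vertices. These strings have length at most $\ell$.
\end{definition}

A conjunction of query relations is again a query relation, by concatenation, and the lengths add.

\begin{lemma}[Halving lemma]\label{halving}
For all sufficiently large $s$, every circuit relation of size $s$ on $K_5$ has a reduction of cost $0$ and error at most $1/s$ to the conjunction of a circuit relation of size $s/2$ and a query relation of length $(\log s)^{O(1)}$.
\end{lemma}

We prove this in Section \ref{sec-halving}. Because the cost is zero, we can use it many times and then pay only once, for all the queries together.

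\begin{corollary}[Logarithmic step]\label{logstep}
For all sufficiently large $s$, every circuit relation of size $s$ on $K_5$ has a reduction of cost $O(1)$ and error at most $2/\log s$ to a circuit relation of size $(\log s)^{O(1)}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{halving} until the size of the circuit is at most $\log s$. The total error is at most $2/\log s$, and the queries combine into one query relation of length $\ell=(\log s)^{O(1)}$.

We pad the strings to length $\ell$ and use Lemma \ref{compare} with $t=2$. For each vertex $j$, let $e,e'$ be the first pair at $j$. Choose four vectors in $\Z_W^{10\ell}$ uniformly subject to their sum being $\phi(b_j)$. Give two of them, with sum $\sigma_1$, to the two ends of $e$. Give the other two, with sum $\sigma_2$, to the two ends of $e'$. No edge sees all four, so this is private. The edges $e$ and $e'$ send
$$\rho_1(F_j(x_j,a_j),\sigma_1)\qquad\text{and}\qquad\rho_2(F_j(x_j,a'_j),\sigma_2),$$
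and the transcript is accepted if the right-hand side of \eqref{criterion} holds for every $j$.

The target circuit checks the remaining circuit of size $\log s$, and checks for each $j$ that $a_j=a'_j$ and $\sigma_1+\sigma_2=\phi(b_j)$. It has size $(\log s)^{O(1)}$. Lemma \ref{compare} shows that this last step is sound and has no error.
\end{proof}

\begin{proof}[Proof of Lemma \ref{verify} for $d=2$]
Apply Corollary \ref{logstep} as long as the size exceeds $\max(s_0,2^{4L})$, where $s_0$ is a large constant, and then use the trivial verifier. Two consecutive steps take a size $s$ to at most $\log s$, so there are $O(\inv_2(s)+1)$ steps. Each step at least halves the logarithm of the size, so the errors sum to at most $1/L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{verify} for $d\ge3$]
We induct on $d$; constants may depend on $d$. Let $G_{d-1}$ have vertex set $J$ and input vertices $I$. Define $G_d$ on $J\times\{0,1\}$ to have the edges
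$$(e\times\{i\})\cup\{(w,1-i)\},\qquad e\in G_{d-1},\quad w\in I,\quad i\in\{0,1\}.$$
Its input vertices are $I\times\{0\}$, but we also consider circuit relations on $I\times\{1\}$. Every edge of $G_d$ meets each copy of $J$ inside an edge of $G_{d-1}$. So it contains at most two vertices of each copy of $I$, and a verifier for $G_{d-1}$, run on either copy, is a verifier for $G_d$.

Suppose that a circuit relation on $I\times\{i\}$ has a $G_{d-1}$-verifier of cost at most $m$, where $m\geq1$. We claim that it then reduces, in $G_d$, to a circuit relation of size $2^{O(m)}$ on $I\times\{1-i\}$, with cost $O(1)$ and the same error.

To see this, run the verifier on copy $i$ and keep its tests, but do not send its messages $g_e$. Pad these to length $m$, and use Lemma \ref{compare} with $t=5$. For each $e\in G_{d-1}$, give the five vertices $(w,1-i)$, $w\in I$, vectors $\sigma_{e,w}$ chosen uniformly subject to $\sum_w\sigma_{e,w}=\phi(g_e)$. No edge sees all five, so this is private. The edge $(e\times\{i\})\cup\{(w,1-i)\}$ sends $\rho_w(g_e,\sigma_{e,w})$, and we accept if the right-hand side of \eqref{criterion} holds for every $e$. The target relation asserts that there is an accepted transcript $(b_e)$ of the old verifier with $\sum_w\sigma_{e,w}=\phi(b_e)$ for all $e$. A circuit of size $2^{O(m)}$ checks this by running through the accepted transcripts. If everything passes, then $g_e=b_e$ for all $e$, so the old verifier passes too. This proves the claim.

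Now let $s$ and $L$ be given. Put $T:=2\inv_d(s)+1$ and $L':=2LT$, and let $K$ be the larger of $2^{C_{d-1}L'}$ and a large constant. By the claim and the induction hypothesis, there is a step of cost $O(1)$ and error at most $1/L'$ which takes any size $s'$ to a size
\begin{equation}\label{stepup}
2^{O(\inv_{d-1}(s')+K)}.
\end{equation}
Repeat this step while $\inv_{d-1}(s')>K$. In this range, if $u:=\inv_{d-1}(s')$, then one step gives size $2^{O(u)}$. Since $\inv_{d-1}\le\inv_2$, a second step gives size $2^{O(\inv_2(u))}\le u$. As $\inv_d(\inv_{d-1}(s'))=\inv_d(s')-1$ for $s'\ge2$, the repetition ends within $T-1$ steps.

One more step gives size $2^{O(K)}$, by \eqref{stepup}. We finish with a $G_{d-1}$-verifier of error at most $1/(2L)$, whose cost is
$$O\big(\inv_2(2^{O(K)})\big)+2^{2C_{d-1}L}=O(\log L')+2^{2C_{d-1}L}.$$
The total error is at most $T/L'+1/(2L)=1/L$, and the total cost is $O(T)+2^{O(L)}$.
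\end{proof}

\section{Proof of the halving lemma}\label{sec-halving}

Besides the inequalities of Hoeffding and Chernoff, we use two standard facts about circuits. First, $K$ records can be sorted by a network of $O(K\log^2K)$ comparators \cite{batcher}. Second, over any field, a polynomial of degree less than $K$ can be evaluated at, or interpolated from, $K$ fixed points with $K(\log K)^{O(1)}$ arithmetic operations \cite[Chapters 8 and 10]{gg}.

Let $R$ be a circuit relation of size $s$, with $s$ large. Let $\lambda$ be the least power of two with $\lambda\ge\log s$. Put $W:=\lambda^{C_1}$, where $C_1\ge3$ is an absolute integer constant to be fixed at the end.

The plan is to turn $R$ into a linear equation with only $O(s\log\lambda/\lambda)$ coordinates, and to check this equation by a sum of squares. We shall see that the sum is determined, accurately enough, by a small fraction of the coordinates. Finally we reduce the task of looking up these coordinates to a short query.

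\subsection*{Linearisation}
Let $Q$ be a product of $\lfloor\log s/(100\log\lambda)\rfloor$ distinct primes in $(5,\lambda]$. These exist by the prime number theorem, and $Q\le s^{1/100}$.

Share the value of each wire of the circuit among the five vertices. There are $O(s)$ constraints, saying that the inputs and gates are correct and that the output is $1$. Together they imply $x\in R$. Each involves $O(1)$ bits, and each of these bits is known to some vertex. Distribute the constraints evenly among the primes dividing $Q$.

Write a constraint assigned to the prime $p$ as the vanishing of a polynomial over $\F_p$ in its bits, and evaluate this polynomial by $O(1)$ additions and multiplications. For each value $v$ in the evaluation, including the bits themselves, choose a uniformly random $q_v\in\F_p[t]$ of degree at most $2$ with $q_v(0)=v$, and give $q_v(j)$ to vertex $j$. Any two of these five shares are uniform, so privacy holds.

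There are $c_1,\dots,c_5\in\F_p$ with $q(0)=\sum_jc_jq(j)$ whenever $\deg q\le4$. The condition that five shares come from a polynomial of degree at most $2$ is a pair of linear equations. Given this, the conditions that $v$ equals a constant or a bit known to some vertex, or that $v+v'=v''$, are linear. The condition $vv'=v''$ reads
$$\sum_jc_j\big(q_v(j)q_{v'}(j)-q_{v''}(j)\big)=0.$$
Thus each constraint is implied by $O(1)$ equations over $\F_p$, each of the form $\sum_j(\text{a quantity known to }j)=0$, and honest data satisfy these equations. By the Chinese remainder theorem, all the equations combine into a single one,
$$z_1+\dots+z_5=0\quad\text{in }\Z_Q^{n/2},$$
where $z_j$ is known to $j$. After padding, $n$ is a power of two comparable to $s\log\lambda/\lambda$.

Choose a linear map $\Phi:\Z_Q^{n/2}\to\Z_Q^n$ such that the image of each non-zero vector has at least $n/100$ non-zero coordinates. (Use the Gilbert--Varshamov bound modulo each prime.) Draw $\omega_1,\dots,\omega_5\in\Z_Q^n$ uniformly subject to $\sum_j\omega_j=0$. This is the random draw of the reduction. Let $u_j\in\{0,\dots,Q-1\}^n$ represent $\Phi z_j+\omega_j$; it is known to $j$. For arbitrary data we have
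\begin{equation}\label{sos}
\Big\|\sum_ju_j-Q\theta\Big\|^2<\frac n{100}\ \text{ for some }\theta\in\Z^n\quad\Longrightarrow\quad x\in R.
\end{equation}
For honest data, $\sum_ju_j=Q\theta$ with $\theta\in\{0,\dots,4\}^n$.

\subsection*{The dealer}
The rest of the extra data is described through a Boolean circuit, the \emph{dealer}. Its inputs are the five numbers $\|u_j\|^2$ and a string called the \emph{witness}. The witness lists every value described below as drawn or supplied. The dealer performs certain checks, including that the entries of the witness lie in their stated ranges. It outputs some bit strings for each edge, called that edge's \emph{keys}, and five strings $b_1,\dots,b_5$.

We share the witness and the $b_j$ among all five vertices, and we share each key among the two ends of its edge. An edge therefore knows its own keys, and its tests may use them. The target circuit reconstructs all these strings and runs the dealer. It accepts if the checks succeed and the reconstructed keys and $b_j$ equal the dealer's outputs.

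This has two consequences. In proving soundness, we may assume that the keys come from a single witness which satisfies the dealer's checks. In proving privacy, it suffices to show that the honest keys of any one edge are jointly uniform, given $x$, $\omega$ and the data from the linearisation. Everything else that the edge sees is an incomplete set of shares.

\subsection*{Sparse carries}
Let $\theta\in\{0,\dots,4\}^m$ and $\alpha\in\{0,\dots,W-1\}^m$. Define $\beta\in\{0,\dots,W-1\}^m$ and $\gamma\in\{0,1\}^m$ by
\begin{equation}\label{carry}
\alpha+\theta=\beta+W\gamma.
\end{equation}
Call a position $i$ \emph{high} if $\alpha_i\ge W-4$. The vector $\gamma$ is supported on the high positions, and these depend on $\alpha$ alone. Say that $\alpha$ is \emph{typical for} $u\in\Z^m$ if $|\langle u,\alpha-\frac{W-1}2\mathbf 1\rangle|\le m^{2/3}$. If both $\alpha$ and $\beta$ are typical for $u$, then \eqref{carry} gives
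\begin{equation}\label{sparse}
\big|\langle u,\theta\rangle-W\langle u,\gamma\rangle\big|\le2m^{2/3}.
\end{equation}
If $\theta$ is fixed and $\alpha$ is uniform, then $\beta$ is also uniform. For a fixed $u\in\{0,\dots,U\}^m$, each of $\alpha$ and $\beta$ then fails to be typical with probability at most
\begin{equation}\label{hoeff}
2\exp\big(-2m^{1/3}/(UW)^2\big).
\end{equation}

\subsection*{Round zero}
The witness supplies $\theta\in\{0,\dots,4\}^n$, which honestly is $Q^{-1}\sum_ju_j$. Each edge $\{i,j\}$ tests that
\begin{equation}\label{pairtest}
\big|\langle u_i,u_j\rangle-n(Q-1)^2/4\big|\le n^{2/3}.
\end{equation}
For each vertex $j$, independently, draw $\alpha$ uniformly, and define $\beta$ and $\gamma$ by \eqref{carry}. One edge of the first pair at $j$ receives the key $\alpha$, and the other receives $\beta$. Each tests that its key is typical for $u_j$.

Cut the $n$ positions into blocks of length $W\lambda^2$. Sort each block with the high positions first, breaking ties by index, and select the first $8\lambda^2$. This gives a list of $M_0:=8n/W$ positions which depends only on $\alpha$. The dealer checks that the list contains every high position. For each listed position $i$, the witness supplies a \emph{claimed value} $\tilde u_{j,i}\in\{0,\dots,Q-1\}$, which honestly is $u_{j,i}$. The dealer computes $\Lambda_j:=W\sum_i\tilde u_{j,i}\gamma_i$, summing over the list, and checks that
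\begin{equation}\label{dealercheck}
\Big|\sum_j\|u_j\|^2+5n(Q-1)^2-2Q\sum_j\Lambda_j+Q^2\|\theta\|^2\Big|\le\frac n{200}.
\end{equation}

Suppose that the tests hold, the lists contain all high positions, and the claimed values are true. By \eqref{sparse} and \eqref{pairtest}, the expression inside \eqref{dealercheck} then differs from $\|\sum_ju_j-Q\theta\|^2$ by at most $20(Q+1)n^{2/3}<n/200$. In this situation \eqref{dealercheck} holds for honest data, and for arbitrary data it implies $x\in R$, by \eqref{sos}.

It remains to certify the claimed values. Let $\F$ be the field with $2^{2\lambda}$ elements, identified with bit strings of length $2\lambda$, and put $r:=\log n\le\lambda$. Identify the positions with $\{0,1\}^r\subseteq\F^r$, and regard integers less than $Q$ as elements of $\F$ through their binary digits. Let $f_j:\F^r\to\F$ be the multilinear polynomial with $f_j(i)=u_{j,i}$. It has degree at most $\lambda$, and it is known to $j$. The claimed values are $M_0$ claims about values of $f_j$.

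\subsection*{The later rounds}
Each of the rounds $1,2,\dots$ halves the number of claims. The five vertices are treated separately, with independent randomness, so fix $j$ and write $f=f_j$. The \emph{active} edges are the second pair at $j$ in odd rounds, and the first pair at $j$ in even rounds.

Suppose that a round begins with $M$ claims $f(p_i)=v_i$. Fix distinct elements $t_1,\dots,t_M,t'_1,\dots,t'_M$ of $\F$, and a set $T\subseteq\F$ of $4M\lambda$ further elements. For a polynomial $P\in\F[t]$, let $w(P)$ list, for each $t\in T$, the $2\lambda$ bits of $P(t)$ and their complements. This is a $0$--$1$ vector of length $m:=16M\lambda^2$. The number of bits in which the values of $P$ and $\tilde P$ on $T$ differ is $m/2-\langle w(P),w(\tilde P)\rangle$.

\begin{itemize}
\item Step 1. Draw $p'_1,\dots,p'_M\in\F^r$ uniformly. Let $\Gamma:\F\to\F^r$ be the polynomial curve of degree less than $2M$ with $\Gamma(t_i)=p_i$ and $\Gamma(t'_i)=p'_i$. Both active edges receive the lists $(p_i)$ and $(p'_i)$ as keys. In round $1$ only, they receive the vector $\alpha$ of round zero instead of $(p_i)$; it determines that list. Both edges now know $P:=f\circ\Gamma$, which has degree less than $2M\lambda$.

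\item Step 2. The witness supplies a polynomial $\tilde P$ of degree less than $2M\lambda$, which honestly is $P$. The dealer checks that $\tilde P(t_i)=v_i$ for all $i$.

\item Step 3. Draw a new uniform $\alpha\in\{0,\dots,W-1\}^m$, and define $\beta,\gamma$ by \eqref{carry} with $w(\tilde P)$ in place of $\theta$. One active edge receives $\alpha$, the other receives $\beta$, and each tests that its key is typical for $w(P)$. The dealer checks that
\begin{equation}\label{roundcheck}
W\langle w(\tilde P),\gamma\rangle\ge m/2-2m^{2/3}.
\end{equation}

\item Step 4. Call $t\in T$ \emph{marked} if one of its $4\lambda$ positions is high. Sort $T$ with the marked elements first, breaking ties in a fixed order, and let $S$ consist of the first $M/2$. The dealer checks that $S$ contains every marked element. The new claims are $f(\Gamma(t))=\tilde P(t)$ for $t\in S$.
\end{itemize}

We stop after the odd round which leaves a number of claims in $[W^{12},4W^{12})$. Both edges of the first pair at $j$ then receive the remaining list of points as a key. These two keys are $a_j$ and $a'_j$, and $b_j$ is the list of the remaining claimed values. Let $F_j$ evaluate $f_j$ on a list of points. This defines a query relation of length $\lambda^{O(1)}$. The reduction sends no messages, so its cost is $0$. We now verify its other properties.

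\subsection*{Soundness}
Suppose that all tests hold and that both target relations hold. The query relation says that the final claims are true. We show that if the new claims of a round are true, then so are the old ones.

The vectors $w(P)$ and $w(\tilde P)$ agree at all positions belonging to $S$, and hence on the support of $\gamma$. So \eqref{roundcheck} and \eqref{sparse} give $\langle w(P),w(\tilde P)\rangle\ge m/2-4m^{2/3}$. Thus $P$ and $\tilde P$ differ at no more than $4m^{2/3}$ elements of $T$. Since $m\ge W^{12}$, this number is less than $m/(8\lambda)=2M\lambda$. The two polynomials therefore agree at more than $2M\lambda$ points, and are equal. It follows that $f(p_i)=P(t_i)=\tilde P(t_i)=v_i$.

Working backwards, we find that the claimed values of round zero are true, and so $x\in R$.

\subsection*{Privacy}
Condition on $x$, $\omega$ and the data from the linearisation. The keys attached to different vertices $j$ are then independent. So fix $j$ and an edge containing it. We show that each key which this edge receives for $j$ is uniform, conditionally on the keys it received before.

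The points $p'_i$ and the vectors $\alpha$ are freshly drawn. Each $\beta$ is a fresh $\alpha$ translated, modulo $W$, by a vector determined earlier. The vector $\alpha$ of round zero is the first key that an edge of the second pair receives.

The only other keys are the lists $(\Gamma(t))_{t\in S}$ produced by the rounds $1,2,\dots$. The set $S$ depends only on the vector $\alpha$ of its round, which is independent of $\Gamma$ and of the earlier rounds. Condition on $S$ and on all earlier rounds. Then $\Gamma$ is uniform among the curves of degree less than $2M$ with the $M$ prescribed values $\Gamma(t_i)=p_i$. Its values at the $M/2$ parameters in $S$ are therefore independent and uniform. An edge which receives this list was inactive in the round that produced it, so all its previous keys for $j$ are fixed by our conditioning. This proves privacy.

\subsection*{The error}
Take honest data. Over the draw of $\omega$, any two of the $u_j$ are independent and uniform. So \eqref{pairtest} fails with probability at most $2\exp(-2n^{1/3}/Q^4)$. The typicality tests are covered by \eqref{hoeff}, with $m=n$ and $U\le s^{1/100}$ in round zero, and with $m\ge W^{12}$ and $U=1$ afterwards.

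A block in round zero has $4\lambda^2$ high positions on average, and we allow twice as many. In a later round the expected number of high positions is $64M\lambda^2/W\le M/4$, and we allow $M/2$ marked elements.

Each of these bad events thus has probability $\exp(-\Omega(\lambda^2))$, and there are $O(s)$ of them. If none occurs, then \eqref{dealercheck} holds as noted above, \eqref{roundcheck} follows from \eqref{sparse}, and the remaining checks and the query relation hold by construction. So the error is at most $1/s$.

\subsection*{The size of the target circuit}
In round zero, the vectors $\alpha,\beta,\gamma,\theta$ have $n$ entries of $O(\log\lambda)$ bits each, and $\|\theta\|^2$ is computed by a tree of adders. Within each block we sort records consisting of a flag, the index within the block, and $\gamma_i$. These records also have $O(\log\lambda)$ bits. All this takes $O(n\log^3\lambda)$ gates, including the extra copies of $\alpha$ used in round $1$.

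The rest of round zero takes at most $M_0\lambda^{C_0}$ gates. By fast interpolation, evaluation and sorting, a later round with $M$ claims takes at most $M\lambda^{C_0}$ gates. Here $C_0$ is an absolute integer constant which does not depend on $C_1$, because $\log W\le\lambda$ for large $s$. Reading the shares, reconstructing the strings and comparing them with the dealer's outputs increases the size by a constant factor. Taking $C_1:=\max(C_0,3)$, we get total size
$$O\big(n\log^3\lambda+n\lambda^{C_0}/W\big)=O\big(s\log^4\lambda/\lambda\big)\le s/2.$$
This proves Lemma \ref{halving}, and with it Lemma \ref{verify}, Theorem \ref{lower} and Corollary \ref{cliques}. \qed

\begin{remark}
The halving lemma cannot be continued to give a verifier of bounded cost, which would contradict the removal lemma. The queries have to address all of the data, so their length remains polylogarithmic in the original size, and they must be paid for before the process can start again. Each payment of $O(1)$ bits gains about one exponential, and this matches one step of the iteration in Section \ref{sec-upper}.
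\end{remark}

\end{document}
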